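\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\la}{\lambda}
\newcommand{\RC}{\mathrm{RC}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ph}{\hat{p}}

\begin{document}

\title{Rigged configurations label the solutions of the Bethe equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The solutions of the nested Bethe equations of the $\mathfrak{gl}_n$ Heisenberg chain
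are shown to be canonically labelled by rigged configurations. The closed isotropic chain
is joined to the $U_q(\mathfrak{gl}_n)$-invariant open chain by a family along which no two
solutions meet. As $q\to0$ the roots of every solution form strings, and the centres of the
strings tend to roots of unity that record the riggings. For widely separated
inhomogeneities the solutions are labelled by standard tableaux. The resulting map from
tableaux to rigged configurations is proved to be the bijection of Kerov, Kirillov and
Reshetikhin.
\end{abstract}

\maketitle

\section{Introduction}

Kostka polynomials are generating functions of two kinds of objects: tableaux or crystal
paths on one side, and rigged configurations on the other. The second description comes from
the Bethe Ansatz. Bethe~\cite{Bethe} counted the solutions of his equations on the
assumption that their roots group into strings. Kerov, Kirillov and Reshetikhin~\cite{KKR}
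did the same for $\mathfrak{gl}_n$, recording the lengths of the strings by a configuration
$\nu$ and their quantum numbers by riggings $J$. They showed that the count comes out right
by constructing a bijection $\Phi$ from standard tableaux to rigged configurations. It was
generalized in~\cite{KR,KSS}, and Deka and Schilling~\cite{DS} extended it from highest
weight paths to all paths.

It is customary to say that rigged configurations label the solutions of the Bethe
equations. This statement rests on the string hypothesis, which taken literally is false for
the isotropic chain~\cite{EKS}. Moreover the algorithm that defines $\Phi$ makes no
reference to the equations. One would like to know which rigged configuration belongs to a
given solution, and what $\Phi$ has to do with it.

In this paper we answer both questions for the chain of $L$ vector representations, for all
$n$, all $L$ and all highest weights. There are three statements.
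\begin{enumerate}
\item The equations of the closed isotropic chain and of the $U_q(\mathfrak{gl}_n)$-invariant
open chain with $0<q<1$ belong to one family. Over a contractible set of parameters their
solutions are real and never collide (Proposition~\ref{prop:real}).
\item As $q\to0$ the string hypothesis becomes exact for \emph{every} solution. The $k$-th
string of colour $a$ and length $s$ has its centre at
\[
-\exp\Bigl(\pm\pi i\,\frac{J^{(a,s)}_k+k}{p^{(a)}_s+m^{(a)}_s+1}\Bigr)
\]
for a rigged configuration $(\nu,J)$ with multiplicities $m^{(a)}_s$ and vacancy numbers
$p^{(a)}_s$. Each rigged configuration occurs exactly once.
\item Sending the inhomogeneities to infinity one after another attaches a standard tableau
$b$ to each solution, and $(\nu,J)=\Phi(b)$.
\end{enumerate}
The last two make up Theorem~\ref{thm:main}. In the proof the algorithm for $\Phi$ is
carried out by the roots themselves. When one inhomogeneity moves off to infinity it pulls
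one root out of the shortest singular string of colour $1$, then one root out of the shortest
singular string of colour $2$ that is at least as long, and so on.

Completeness of the Bethe Ansatz for the closed chain was proved by Mukhin, Tarasov and
Varchenko~\cite{MTV:Y,MTV:real} in terms of discrete Wronskians, with no reference to
strings. The labelling of those solutions by tableaux is developed by Chernyak, Leurent and
Volin~\cite{CLV}, following Marboe and Volin~\cite{MV}; a comparison with $\Phi$ is
suggested by that work. The idea that strings become exact at $q=0$ is the basis of the work
of Kuniba and Nakanishi~\cite{KN}. They count generic string solutions of closed chains and
arrive at a different formula, which is not a sum over rigged configurations. The closest
precedent for statement (3) is Purbhoo's theorem~\cite{P} that the monodromy of the ordinary
Wronski map is jeu de taquin, and like him we work over Puiseux series. Statement (1) is
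obtained by deforming the orientation of Levinson and Purbhoo~\cite{LP}. We also use the
determinant solution of the Hirota equation~\cite{KLWZ}, and the idea of reading quantum
numbers from its zeros~\cite{KP}.

As an application we show that changing the sign of all Bethe roots complements the
riggings, and we determine which sign-invariant solutions of the spin $\frac12$ chain of
even length are singular (Corollary~\ref{cor:flip}). Rules of this kind were conjectured by
Kirillov and Sakamoto~\cite{KS} from numerical data. Tensor factors $B^{r,s}$ other than
$B^{1,1}$ are not treated here.

The plan of the paper is as follows. Section~\ref{sec:RC} recalls $\Phi$ and breaks its
algorithm into single moves. In Section~\ref{sec:bethe} we define the solutions and label
them by paths. Section~\ref{sec:main} contains Theorem~\ref{thm:main}, its proof and its
corollaries. The proofs of two propositions are deferred to the appendices.

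\section{Paths and rigged configurations}\label{sec:RC}

\subsection{The bijection}
Fix $n\ge2$ and a partition $\la$ of $L$ with at most $n$ parts. A \textbf{path} of weight
$\la$ is a highest weight element $b=b_L\otimes\cdots\otimes b_1$ of
$(B^{1,1})^{\otimes L}$ of that weight. Equivalently, it is a standard tableau of shape
$\la$, with the entry $l$ in row $b_l$. Let $f^\la$ be the number of paths. We write
$\chi(S)$ for the truth value of a statement $S$ and $\epsilon_r$ for the $r$-th unit vector.

A \textbf{node} is a pair $(a,s)$ with $1\le a<n$ and $s\ge1$. A configuration is a sequence
of partitions $\nu^{(1)},\dots,\nu^{(n-1)}$ with $|\nu^{(a)}|=\la_{a+1}+\dots+\la_n$. The
parts of $\nu^{(a)}$ are the strings of colour $a$, and $m_s^{(a)}$ of them have length $s$.
With $m^{(0)}_i=m^{(n)}_i=0$, the vacancy numbers are
\[
p_s^{(a)}(\nu,L)=L\delta_{a,1}+\sum_{i\ge1}\min(s,i)
\bigl(m_i^{(a-1)}-2m_i^{(a)}+m_i^{(a+1)}\bigr).
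\]
A \textbf{rigged configuration} $(\nu,J)\in\RC(\la)$ assigns to the strings of each node
integers $0\le J^{(a,s)}_1\le J^{(a,s)}_2\le\dots\le p^{(a)}_s$. A string is singular if its
rigging is $p^{(a)}_s$.

The map $\delta$ is defined as in~\cite[Section 4]{DS}. For $a=1,2,\dots$ select a shortest
singular string of colour $a$ that is no shorter than the string selected before it. Let
$\rk(\nu,J)\le n$ be the first $a$ for which none exists. Shorten each selected string by
one and make it singular for the new vacancy numbers, computed with $L-1$. We use two facts
from~\cite{KKR,KSS}. All vacancy numbers of a rigged configuration are nonnegative, and
$\delta$ is a bijection from $\RC(\la)$ to the union of the sets $\RC(\la-\epsilon_r)$ over
the partitions $\la-\epsilon_r$, where $r=\rk(\nu,J)$. The bijection $\Phi$ is determined by
\[
\rk(\Phi(r\otimes b'))=r,\qquad \delta(\Phi(r\otimes b'))=\Phi(b').
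\]

\subsection{The algorithm in single moves}
Let $L\ge1$. We attach to an element of $\RC(\la)$ a sequence of \textbf{stages}
$M=0,1,2,\dots$. Stage $M$ consists of a position $(r,\ell)$ with $r+\ell=M+1$ and a
collection $(\nu,J)$ of rigged strings. For each node put
\begin{equation}\label{eq:N}
\begin{aligned}
\ph^{(a)}_s&=p^{(a)}_s(\nu,L-1)+(\delta_{a,r}-\delta_{a,r-1})\chi(s\ge\ell),\\
N^{(a)}_s&=\ph^{(a)}_s+m^{(a)}_s+1.
\end{aligned}
\end{equation}
Stage $0$ is the given rigged configuration with position $(1,0)$. The next stage is
obtained by one of two moves.
\begin{itemize}
\item[(P)] If a string of colour $r$ and length $\ell$ has rigging $\ph^{(r)}_\ell$, shorten
it by one, give it the rigging $\ph^{(r)}_{\ell-1}$ if $\ell>1$, and go to $(r+1,\ell)$.
\item[(H)] Otherwise keep $(\nu,J)$ and go to $(r,\ell+1)$.
\end{itemize}
Those of the pairs $(r,\ell)$ and $(r-1,\ell-1)$ that are nodes are called \textbf{active}.

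\begin{lemma}\label{lem:stages}
\mbox{}
\begin{enumerate}
\item In every stage $\ph^{(a)}_s\ge0$ and $0\le J^{(a,s)}_k\le\ph^{(a)}_s$.
\item A move from $(r,\ell)$ to $(r',\ell')$ lowers $N^{(r)}_\ell$ by one and raises
$N^{(r'-1)}_{\ell'-1}$ by one, where these are defined, and fixes the other $N^{(a)}_s$.
In particular $N^{(a)}_s\ge2$ at active nodes.
\item In every stage $M\ge M_0:=L+n+1$ one has $\ell>L+1$, and $(\nu,J)$ and $r$ are the
values of $\delta$ and $\rk$ on the given rigged configuration.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:N}, move (P) changes no $\ph^{(a)}_s$, while move (H) lowers $\ph^{(r)}_\ell$
and raises $\ph^{(r-1)}_\ell$ by one. Hence $\ph^{(a)}_s$ is the initial vacancy number as
long as $\ell\le s$, and it is the vacancy number of the final configuration once $\ell>s$.
So the moves carry out $\delta$, which gives (3) and $\ph^{(a)}_s\ge0$. The rest is read off
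from the moves.
\end{proof}

\begin{example}\label{ex:stages}
Let $n=2$ and $\la=(2,2)$, and take one string of length $2$ with rigging $0$. The positions
are $(1,0),(1,1),(1,2),(2,2),(2,3),\dots$. The second move lowers $\ph^{(1)}_1$ from $2$ to
$1$. The third produces a string of length $1$ with rigging $1$. The corresponding path is
$2\otimes2\otimes1\otimes1$.
\end{example}

\section{Solutions of the Bethe equations}\label{sec:bethe}

\subsection{Wronskians}
Let $c=t+t^{-1}$ and $h$ be parameters. For $u\in\C$ and $j\ge0$ let $u^{[\pm j]}$ be the
two numbers with
\[
u^{[j]}+u^{[-j]}=(t^j+t^{-j})u,\qquad
u^{[j]}u^{[-j]}=u^2+h\Bigl(\frac{t^j-t^{-j}}{t-t^{-1}}\Bigr)^2.
\]
The right-hand sides are polynomials in $u,c,h$. Three cases have names.
\begin{itemize}
\item The \textbf{open chain}: $t=q^{-1}>1$ and $h=c^2-4$. With $u=u(x)=x+x^{-1}$ one has
$u^{[j]}=u(t^jx)$. Put $f^{[j]}(x)=f(t^jx)$ and $\sigma=x-x^{-1}$.
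\item The \textbf{closed chain}: $c=2$ and $h=\frac14$. Here $u^{[j]}=u+ij/2$. Put
$f^{[j]}(u)=f(u^{[j]})$ and $\sigma=1$.
\item The \textbf{Gaudin point}: $c=2$ and $h=0$. Here $u^{[j]}=u$.
\end{itemize}
Every pair with $c\ge2$ and $h>0$ reduces to one of the first two by rescaling $u$. The
\textbf{$k$-segment} at $u$ is the multiset $u^{[k-1]},u^{[k-3]},\dots,u^{[1-k]}$. Removing
one of its ends leaves the $(k-1)$-segment at $u^{[1]}$ or at $u^{[-1]}$.

For polynomials $P_1,\dots,P_k$ let $\Wr(P_1,\dots,P_k)(u)$ be the value of the symmetric
polynomial $\det(P_i(\xi_j))/\prod_{i<j}(\xi_i-\xi_j)$ on the $k$-segment at $u$. Suppose
that $P_i$ is monic of degree $\mu_i+k-i$ for a partition $\mu$. Then the Wronskian has
degree $|\mu|$, with leading coefficient the Schur function
$s_\mu(t^{k-1},t^{k-3},\dots,t^{1-k})$, provided this number is nonzero.

Let $\Omega_\la\cong\C^L$ be the Schubert cell of spaces $V\subset\C[u]$ that have a basis
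$P_1,\dots,P_n$ with $P_j$ monic of degree $d_j=\la_j+n-j$. For $0\le a\le n$ let $Q_a$ be
the monic multiple of $\Wr(P_{a+1},\dots,P_n)$, so that $Q_n=1$.

\begin{definition}\label{def:sol}
A \textbf{solution} of weight $\la$ with inhomogeneities $u_1,\dots,u_L$ is a space
$V\in\Omega_\la$ for which $Q_0$ equals $\phi=\prod_l(u-u_l)$. For $1\le a<n$ the zeros of
$Q_a$ are its Bethe roots of colour $a$.
\end{definition}

Put $\tilde Q_a=\Wr(P_a,P_{a+2},\dots,P_n)$. By the Desnanot--Jacobi identity
$Q_a^{[1]}\tilde Q_a^{[-1]}-Q_a^{[-1]}\tilde Q_a^{[1]}$ is a nonzero constant times
$\sigma Q_{a-1}Q_{a+1}$. Hence
\begin{equation}\label{eq:bethe}
(\sigma Q_{a-1}Q_{a+1})^{[1]}Q_a^{[-2]}+(\sigma Q_{a-1}Q_{a+1})^{[-1]}Q_a^{[2]}=0
\quad\text{at the zeros of $Q_a$.}
\end{equation}
These are the nested Bethe equations of the closed chain~\cite{Bethe,KKR} and of the open
chain~\cite{PS,dVGR}. The homogeneous chains have $u_l=0$ and $u_l=2$ respectively.
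Definition~\ref{def:sol} is the usual way to discard the spurious solutions
of~\eqref{eq:bethe}; see~\cite{MV,BGJN}. For the closed chain, solutions in this sense
correspond to the common eigenlines of the transfer matrices on the highest weight vectors
of weight $\la$~\cite{MTV:Y,CLV}. We will not use the transfer matrices.

Let $\HH$ be the set of $(c,h)\in\C^2$ with $s_\mu(t^{n-1},\dots,t^{1-n})\ne0$ for all
$\mu\subset\la$. It contains all pairs with $c\ge2$. For $(c,h)\in\HH$ the Wronskian is a
linear projection, without base points, of the Schubert variety
$\overline\Omega_\la=\bigcup_{\mu\subset\la}\Omega_\mu$ to $\mathbb P^L$. It is therefore
finite, of degree $\deg\overline\Omega_\la=f^\la$. Near any fibre with $f^\la$ points it is
a covering, also when $(c,h)$ varies.

\subsection{Labelling by paths}
Let $\D$ be the set of real $(c,h,u_1,\dots,u_L)$ with $c\ge2$ and $h>0$ such that either
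$(c^2-4)u_l^2\le4h$ for all $l$, or
\begin{equation}\label{eq:strict}
(c^2-4)u_l^2<4h\quad\text{for all $l<L$.}
\end{equation}
For the open chain these inequalities read $|u_l|\le2$ and $|u_l|<2$. For the closed chain
they always hold. Scaling the $u_l$ to zero shows that $\D$ is contractible.

\begin{prop}\label{prop:real}
At every point of $\D$ there are $f^\la$ distinct solutions of weight $\la$, and each has a
basis of real polynomials.
\end{prop}

The proof is given in Appendix~\ref{app:real}. For the closed chain
see~\cite{MTV:real,MTV:Y}.

Thus the solutions form $f^\la$ continuous \textbf{branches} over $\D$.
Assume~\eqref{eq:strict} and let $u_L\to+\infty$. Then $\phi$ tends in $\mathbb P^L$ to
$\phi'=\prod_{l<L}(u-u_l)$. The fibre of $\overline\Omega_\la$ over $\phi'$ consists of the
solutions of the weights $\la-\epsilon_r$, so it has $\sum_rf^{\la-\epsilon_r}=f^\la$
points. Passing to the limit is therefore a bijection from the branches of weight $\la$ to
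the branches of the weights $\la-\epsilon_r$. By continuity it is independent of the
remaining parameters.

\begin{definition}
For a path $b=r\otimes b'$, the branch $V_b$ is the one that tends to $V_{b'}$ as
$u_L\to+\infty$. The empty path labels the only point of $\Omega_\emptyset$.
\end{definition}

\begin{example}\label{ex:sol}
Let $n=2$, $\la=(2,2)$ and $\phi=u^3(u-u_4)$. Then $Q_1=u^2-u_4u/c+\alpha$, where
\[
(\alpha-h)\bigl((c^2-1)\alpha+h\bigr)=hu_4^2/c^2.
\]
At $u_4=0$ the two solutions are $Q_1=u^2+h$ and $Q_1=u^2-h/(c^2-1)$. As $u_4\to+\infty$ one
Bethe root escapes, and the other tends to $\sqrt{h/(c^2-1)}$ and $-\sqrt{h/(c^2-1)}$
respectively. For $\la=(2,1)$ and $\phi=u^2(u-u_3)$ the Bethe root satisfies
$(c^2-1)u^2-cu_3u-h=0$, and it is the positive one that escapes. So the labels are
$2\otimes2\otimes1\otimes1$ and $2\otimes1\otimes2\otimes1$.
\end{example}

\section{Strings}\label{sec:main}

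For the open chain we regard $Q_a$ as a Laurent polynomial in $x$, and its zeros as points
of $\C^*$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $b$ be a path of weight $\la$ and let $(\nu,J)=\Phi(b)$. Consider the solution $V_b$ of
the open chain with $u_1,\dots,u_L\in[-2,2]$. As $q\to0$ the zeros of $Q_a$ are the numbers
\begin{equation}\label{eq:strings}
y_{a,s,k}^{\pm1}\,q^{\,j}\qquad
(s\ge1,\ \ 1\le k\le m^{(a)}_s,\ \ j=s-1,s-3,\dots,1-s),
\end{equation}
up to factors that tend to $1$ uniformly in the $u_l$. Here
\[
y_{a,s,k}=-\exp\Bigl(\pi i\,\frac{J^{(a,s)}_k+k}{p^{(a)}_s+m^{(a)}_s+1}\Bigr).
\]
\end{theorem}

The numbers~\eqref{eq:strings} determine $(\nu,J)$: the centres of the strings of length $s$
are what is left of the coefficients of $q^{s-1}$ after those of $q^{s+1}$ are removed. This
gives the first corollary.

\begin{corollary}\label{cor:label}
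Fix any point of $\D$, for instance the homogeneous closed chain. Following a solution
within $\D$ to the limit of Theorem~\ref{thm:main} and reading off its strings is a
bijection from the solutions of weight $\la$ to $\RC(\la)$. It does not depend on the route.
The number of solutions with configuration $\nu$ is the term
$\prod_{a,s}\binom{p^{(a)}_s+m^{(a)}_s}{m^{(a)}_s}$ of the fermionic formula if all
$p^{(a)}_s\ge0$, and is zero otherwise.
\end{corollary}

\begin{corollary}\label{cor:flip}
Consider the homogeneous closed chain.
\begin{enumerate}
\item The substitution $u\mapsto-u$ on solutions corresponds to replacing every rigging $J$
of a node $(a,s)$ by $p^{(a)}_s-J$.
\item Let $n=2$ and let $L>0$ be even. A solution fixed by this substitution has the singular
Bethe roots $\pm i/2$ if and only if $\nu^{(1)}$ has an odd number of even parts.
\end{enumerate}
\end{corollary}

\begin{example}
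For the open chain the solution $Q_1=u^2+h$ of Example~\ref{ex:sol} has the zeros
$\pm iq^{\pm1}$. This is one string of length $2$, in agreement with
Example~\ref{ex:stages}. For the closed chain it is the singular solution $\pm i/2$. The
other solution tends to $u=\pm1$ as $q\to0$, which gives two strings of length $1$ with
riggings $0$.
\end{example}

\subsection{The motion of the roots}
We describe the expected position of the roots for all $u_L\ge-2$. Fix an element of
$\RC(\la)$ with its stages, and let $u_1,\dots,u_{L-1}\in[-2,2]$.

The polynomial $U_{N-1}(u)=(x^N-x^{-N})/(x-x^{-1})$ has the zeros $-2\cos(\pi k/N)$ for
$1\le k<N$. Let $N\ge2$ and $\theta\ge0$. By interlacing, $U_{N-1}-\theta U_{N-2}$ has
$N-1$ real zeros, which increase with $\theta$. For $k\le N-2$ the $k$-th smallest runs from
$-2\cos\frac{\pi k}{N}$ to $-2\cos\frac{\pi k}{N-1}$ as $\theta$ runs from $0$ to $\infty$.
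The largest starts at $2\cos\frac{\pi}{N}$ and is $\theta+O(1)$. In particular these zeros
stay away from each other and from $-2$, uniformly in $\theta$.

Define the \textbf{windows}
\[
I_0=[-2,u(t^{1/2})],\qquad I_M=[u(t^{M-1/2}),u(t^{M+1/2})]\quad(M\ge1).
\]
For $u_L\in I_M$ write $u_L=u(w)$ with $|w|\ge1$, and put $z=t^{-M}w$. Using the data of
stage $M$, set for each node
\[
\Pi^{(a)}_s=U_{N-1}-\theta U_{N-2},\qquad N=N^{(a)}_s,\qquad
\theta=\begin{cases}z&\text{if $(a,s)=(r,\ell)$,}\\
z^{-1}&\text{if $(a,s)=(r-1,\ell-1)$,}\\0&\text{otherwise.}\end{cases}
\]
Stage $0$ has no active nodes, so always $\theta\ge0$.

\begin{definition}\label{def:model}
For $u_L\in I_M$ the \textbf{model zeros} of colour $a$ are the following.
\begin{enumerate}
\item The $k$-th string of the node $(a,s)$ in stage $M$ gives the zeros $y^{\pm1}t^j$ for
$j=s-1,s-3,\dots,1-s$. Its \textbf{centre} $y$ is such that $u(y)$ is the
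$(J^{(a,s)}_k+k)$-th smallest zero of $\Pi^{(a)}_s$.
\item If $a<r$ there are the two \textbf{detached} zeros $(wt^{-a})^{\pm1}$.
\end{enumerate}
For a solution $V$, let $\dist(V)$ be the least $\varepsilon$ such that for $1\le a<n$ the
zeros $x$ of $Q_a$ can be matched with the model zeros $x'$ so that
$|x/x'-1|\le\varepsilon$.
\end{definition}

A string sits at the largest zero of $\Pi^{(a)}_s$ exactly when its rigging is
$\ph^{(a)}_s$ and it is the last string of its node. This is how singular strings enter.

In $I_0$ the model zeros are the numbers~\eqref{eq:strings}. For $M\ge M_0$ they are the
numbers~\eqref{eq:strings} for the image under $\delta$, together with the detached zeros,
by Lemma~\ref{lem:stages}. As this does not depend on $M$, we merge the $I_M$ with
$M\ge M_0$ into one last window.

\begin{lemma}\label{lem:junction}
At the common endpoint of $I_M$ and $I_{M+1}$ the two sets of model zeros agree up to factors
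that tend to $1$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let the move go from $(r,\ell)$ to $(r',\ell')$. We have $w=t^{M+1/2}$. Thus $\theta=t^{1/2}$
at $(r,\ell)$ in the old model and at $(r'-1,\ell'-1)$ in the new model, and all other
$\theta$ tend to $0$. By Lemma~\ref{lem:stages}(2), at every node the bounded zeros of the
old and the new $\Pi^{(a)}_s$ have the same limits. Each of the two special nodes has one
further zero, asymptotic to $t^{1/2}$.

In move (H) neither of these two zeros carries a string. In move (P) the first carries the
selected string, whose zeros are asymptotic to $t^{\ell-1/2},t^{\ell-5/2},\dots,t^{3/2-\ell}$
and their inverses. The first of them is the new detached zero $wt^{-r}$. The others form a
string of length $\ell-1$ with centre $t^{-1/2}$. If $\ell>1$ this is the shortened string,
which sits at the largest zero of the new $\Pi^{(r)}_{\ell-1}$.
\end{proof}

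\begin{prop}\label{prop:rigid}
There is an $\eta>0$ with the following property. For every $\varepsilon>0$ there is a $t_0$
such that for $t\ge t_0$, for $u_1,\dots,u_{L-1}\in[-2,2]$ and for $u_L$ in any window,
every solution with $\dist(V)\le\eta$ has $\dist(V)\le\varepsilon$.
\end{prop}

The proof is given in Appendix~\ref{app:rigid}.

\subsection{Proof of Theorem~\ref{thm:main}}
We use induction on $L$, the case $L=0$ being trivial. By continuity we may assume
$|u_l|<2$ for $l<L$. Then $V=V_b$ is defined for all real $u_L$. Write $b=r\otimes b'$ and
$\la'=\la-\epsilon_r$, and use the model attached to $\Phi(b)$.

First fix $t$ and let $u_L\to+\infty$, so that $V\to V_{b'}$. In the standard chart of the
Grassmannian around $\Omega_{\la'}$, the space $V$ has a basis $P_1,\dots,P_n$ that tends to
the reduced echelon basis of $V_{b'}$. Since $V\in\Omega_\la$, the $P_j$ with $j\ne r$ are
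monic of degree $d_j$, and $P_r=\beta u^{d_r}+u^{d_r-1}+\cdots$ with $0\ne\beta\to0$. Hence
the Bethe roots of colour $a$ tend to those of $V_{b'}$, except that for $0\le a<r$ one zero
of $Q_a(u)$ escapes. Comparing the two highest coefficients, that zero is asymptotic to
$-\gamma_a/\beta$, where
\[
\gamma_a=\frac{s_{(\la'_{a+1},\dots,\la'_n)}(t^{n-a-1},\dots,t^{a+1-n})}
{s_{(\la_{a+1},\dots,\la_n)}(t^{n-a-1},\dots,t^{a+1-n})}
=t^{2r-n-a-1}\bigl(1+O(t^{-1})\bigr).
\]
For $a=0$ the escaping zero is $u_L$. So the ratio of the escaping root of colour $a$ to
$u_L$ tends to $t^{-a}(1+O(t^{-1}))$. Now $\Phi(b')=\delta(\Phi(b))$ and $r=\rk(\Phi(b))$.
By the induction hypothesis, for every large $t$ we therefore have $\dist(V)<\eta$ once $u_L$
is large enough.

Let $\varepsilon<\eta/2$ and let $t$ be large. Decrease $u_L$ to $-2$. Within each window
$\dist(V)$ is continuous, and by Proposition~\ref{prop:rigid} it takes no value in
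$(\varepsilon,\eta]$. So it is at most $\varepsilon$ throughout the last window. By
Lemma~\ref{lem:junction} it is at most $\eta$ at the right end of the preceding window, and
hence at most $\varepsilon$ throughout that window. After $M_0$ steps we obtain
$\dist(V)\le\varepsilon$ on $I_0$, which contains $[-2,2]$. The bound on $t$ does not depend
on the $u_l$. \qed

\subsection{Proof of Corollary~\ref{cor:flip}}
Keep $\phi=u^L$ and vary $(c,h)$. The substitution $u\mapsto-u$ permutes the branches. For
the open chain it is $x\mapsto-x$. By Theorem~\ref{thm:main} it replaces the numbers $J_k+k$
of a node by the numbers $p+m+1-J_k-k$. This proves (1).

In (2) the space $V$ has a basis $P_1,P_2=Q_1$ of polynomials of opposite parity. The
$2$-segment at $0$ is $\pm i\sqrt h$, so $\phi(0)=0$ gives $P_1(i\sqrt h)P_2(i\sqrt h)=0$.
The two factors cannot both vanish, because then $\phi$ would also vanish at
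$0^{[2]}=ic\sqrt h$. So the same factor vanishes for all $(c,h)$. We have
$P(-i\sqrt h)=\mu P(i\sqrt h)$ for all $P\in V$, where $\mu=-(-1)^{|\nu^{(1)}|}$ if the
solution is singular and $\mu=(-1)^{|\nu^{(1)}|}$ if not.

Pass to the open chain and use the notation of Appendix~\ref{app:rigid}. At $x=i$ we get
$\tau_{1,1}=\mu\Delta_0^{[2]}$. Let $e$ be the number of parts of $\nu^{(1)}$. By
Theorem~\ref{thm:main} and Step 2 of that appendix, formula~\eqref{eq:product} applies. With
\eqref{eq:stringfactor} it gives $\tau_{1,1}\sim_0x^{-2e}\Delta_0^{[2]}$, and
$\Delta_0^{[2]}$ has no zeros of degree $0$. Hence $\mu=(-1)^e$. So the solution is singular
exactly when $|\nu^{(1)}|-e$ is odd. \qed

\appendix

\section{Proof of Proposition~\ref{prop:real}}\label{app:real}

If $\la$ is a row or a column then $f^\la=1$ and the claim is clear. Assume otherwise. Put
\[
\kappa(u,u')=(u^{[2]}-u')(u^{[-2]}-u')=u^2+u'^2-(c^2-2)uu'+c^2h
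\]
and $R=\prod_{l<l'}\kappa(u_l,u_{l'})$. This is a polynomial in $c$, $h$ and the coefficients
of $\phi$, and through the Wronskian it is a function on $\Omega_\la\times\HH$. At the Gaudin
point it is the discriminant of $\phi$.

The function $R$ does not vanish on $\D$. Indeed, if $(c^2-4)u^2<4h$ then $u^{[\pm2]}$ are
not real. If equality holds for both $u$ and $u'$, then $c>2$ and $u'=\pm u\neq0$, while
$u^{[\pm2]}=(c^2-2)u/2$.

Let $A_{(1,1)}$ be the set of $(V,c,h,u)\in\Omega_\la\times\HH\times\C$ for which the
restriction of $V$ to the $(n-1)$-segment at $u$, viewed as a subscheme of the line, does not
have maximal rank. Define $A_{(2)}$ in the same way with the $(n+1)$-segment. On both sets
$Q_0$ vanishes at $u^{[1]}$ and at $u^{[-1]}$. Both are determinantal, so all their components
have dimension at least $L+1$.

\smallskip\noindent\textbf{The Gaudin point.}
Here $\Wr$ is the ordinary Wronskian up to a constant. For fixed $u$ the condition defining
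$A_\mu$ is the Schubert condition $\mu$ for the osculating flag at $u$. It cuts out an open
subset of a Richardson variety, irreducible of dimension $L-2$. Its translates sweep out an
irreducible hypersurface in $\Omega_\la$, with a real equation $F_\mu$. These two
hypersurfaces make up the locus where $Q_0$ has a multiple zero. By the transversality theorem
of~\cite{MTV:S}, a real-rooted $\phi$ with exactly one double zero and otherwise simple zeros
has $f^{\la/(1,1)}+f^{\la/(2)}=f^\la$ distinct preimages. So the Wronski map is unramified
there, and the discriminant pulls back to the reduced product $F_{(1,1)}F_{(2)}$ up to a
constant.

We use the following theorem of Levinson and Purbhoo~\cite{LP}, which is the real-rooted case
of their degree formula. \emph{Orient the real cell $\Omega_\la$ by the sign of $F_{(1,1)}$.
Then the Wronski map has topological degree $\pm f^\la$ over the set of polynomials with $L$
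distinct real zeros.}

\smallskip\noindent\textbf{Deforming the orientation.}
Choose a component $Z_\mu$ of $A_\mu$ that contains the irreducible part of $A_\mu$ over the
Gaudin point. The map $Z_\mu\to\HH\times\C$ has a fibre of dimension $L-2$. So it is dominant
and $\dim Z_\mu=L+1$. At a general point of $Z_\mu$ the zeros $u^{[1]}$ and $u^{[-1]}$ of
$Q_0$ are therefore distinct, and $\kappa$ vanishes on this pair. Forgetting $u$ has finite
fibres. Hence the image of $Z_\mu$ is dense in an irreducible hypersurface $H_\mu$ of
$\Omega_\la\times\HH$ on which $R=0$.

We claim that $H_{(1,1)}\ne H_{(2)}$. The Wronski map is finite, so it maps $H_\mu$ onto the
irreducible hypersurface $R=0$ in the space of $(\phi,c,h)$. At a general point of that
hypersurface $\kappa$ vanishes on exactly one pair of zeros of $\phi$, and this pair
determines $u=(u^{[1]}+u^{[-1]})/c$. So $H_{(1,1)}=H_{(2)}$ would imply $Z_{(1,1)}=Z_{(2)}$,
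which is false over the Gaudin point.

Let $F$ and $F'$ be irreducible polynomials defining $H_{(1,1)}$ and $H_{(2)}$. Then $FF'$
divides $R$. At the Gaudin point $F$ is divisible by $F_{(1,1)}$ and $F'$ by $F_{(2)}$. So $F$
restricts there to a nonzero constant times $F_{(1,1)}$. Since $F_{(1,1)}^2$ does not divide
the discriminant, the complex conjugate of $F$ is proportional to $F$. We take $F$ real.

\smallskip\noindent\textbf{Conclusion.}
Consider the set of real $(\phi,c,h)$ with $(c,h)\in\HH$ and $R\ne0$. Let $\mathcal U$ be the
connected component that contains the image of $\D$. Taking $c=2$ and $h\to0$ shows that
$\mathcal U$ contains the polynomials with distinct real zeros at the Gaudin point. The
function $F$ does not vanish on the real preimage of $\mathcal U$, and we orient this preimage
by its sign. The Wronski map to $\mathcal U$ is proper, and by the quoted theorem it has
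degree $\pm f^\la$. So over a dense subset of $\mathcal U$ all $f^\la$ solutions are real and
count with the same sign.

A solution of multiplicity $k$ over a point of $\mathcal U$ is a limit of $k$ such solutions.
It is therefore real, and the local degree there is $\pm k$. By the theorem of Eisenbud and
Levine~\cite{EL}, this degree is the signature of a form $(f,g)\mapsto\psi(fg)$ on the
$k$-dimensional real local algebra of the fibre, where $\psi$ is a linear functional. So the
form is definite and the algebra has no nilpotent elements. Hence $k=1$. \qed

\section{Proof of Proposition~\ref{prop:rigid}}\label{app:rigid}

Let $\K$ be the field of complex Puiseux series in $t^{-1}$. A nonzero element has a leading
term $\xi=\alpha t^v$ with $\alpha\in\C^*$, and $v$ is its \textbf{degree}. For
$f=\sum f_kx^k\in\K[x^{\pm1}]$ and $v\in\mathbb Q$ put $\|f\|_v=\max_k(\deg f_k+kv)$. This is
additive on products and extends to $\K(x)$. For example
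\begin{equation}\label{eq:norm}
\|u-u(\beta)\|_v=\max(|v|,|\deg\beta|).
\end{equation}
Write $f\sim_vg$ if $\|f-g\|_v<\|f\|_v$. Let $\ord_\xi f$ be the number of zeros minus the
number of poles of $f$ with leading term $\xi$. If $f\sim_vg$ then $\ord_\xi f=\ord_\xi g$
for all $\xi$ of degree $v$. If $\|f\|_0=0$, let $\bar f\in\C(x)$ be the function with
$f\sim_0\bar f$.

For $V\in\Omega_\la$ over $\K$ put $\rho_a(\xi)=\ord_\xi Q_a=\rho_a(\xi^{-1})$ and
\[
G_a=\frac{\sigma Q_{a-1}Q_{a+1}}{Q_a^{[1]}Q_a^{[-1]}},\qquad
Y_{a,s}=\frac{G_a^{[-s]}}{G_a^{[s]}}.
\]
Since $G_a^{[-s]}(x)=-G_a^{[s]}(x^{-1})$, we have $\|Y_{a,s}\|_0=0$.

For $0\le a\le n$ and $s\ge0$ let $\tau_{a,s}=\det(P_i^{[k]})$, where the column index $k$
runs in decreasing order through
\[
n+s+a-1,\ n+s+a-3,\ \dots,\ n+s-a+1
\]
and then through
\[
n-s-a-1,\ n-s-a-3,\ \dots,\ a+1-n-s.
\]
Let $\Delta_a$ be the determinant $\det(P_i^{[k]})$ with $i>a$ and
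$k=n-a-1,n-a-3,\dots,a+1-n$. It is a constant times $Q_a$ times a Vandermonde determinant, and
$\Delta_{a-1}\Delta_{a+1}/(\Delta_a^{[1]}\Delta_a^{[-1]})$ is a constant times $G_a$.

\begin{lemma}\label{lem:product}
Suppose that $\|Y_{a,s}\|_v<0$ for all nodes $(a,s)$ and all $v>0$. Then
\begin{equation}\label{eq:product}
\tau_{a,s}\sim_v\Delta_0^{[s+a]}\Delta_a^{[-s]}/\Delta_a^{[s]}\qquad\text{for all $v>-1$.}
\end{equation}
For every node, every $\xi$ with $\deg\xi>-1$ and every $\alpha\in\C^*$,
\begin{align}
\rho_a(t^s\xi)&\le\rho_a(t^{-s}\xi)+\rho_0(t^{s+a}\xi),\label{eq:D}\\
\ord_\alpha(1+\bar Y_{a,s})&\ge\ord_\alpha\sigma+\rho_a(\alpha t^{s-1})
-\rho_a(\alpha^{-1}t^{s+1})-\rho_0(\alpha t^{s+a-1}).\label{eq:Q}
\end{align}
\end{lemma}

\begin{proof}
Formula~\eqref{eq:product} is an equality if $s=0$, $a=0$ or $a=n$. We first show that
\begin{equation}\label{eq:laplace}
\tau_{a,s}\sim_v\Gamma_a^{[s]}\Delta_a^{[-s]}\qquad\text{for all $s\ge0$ and $v\ge v_0$,}
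\end{equation}
for some $v_0$, where $\Gamma_a$ is the upper left $a\times a$ minor of $\tau_{a,0}$. If
$s\le v/2$ and $v$ is large, all entries satisfy $P_i^{[k]}\sim_v(t^kx)^{d_i}$. By the
rearrangement inequality the diagonal term then dominates in all three determinants. If
$s\ge v/2$, expand $\tau_{a,s}$ along its first $a$ columns. The term with row set $I$ has
norm
\[
(v+s+n)\sum_{i\in I}d_i+|v-s|\sum_{i\notin I}d_i+O(1),
\]
with an error bounded independently of $v$ and $s$. Since $v+s+n-|v-s|\ge v$, the term
$I=\{1,\dots,a\}$ dominates. This proves~\eqref{eq:laplace}. Its case $s=0$, applied at $v+s$,
gives $\Delta_0^{[s+a]}\sim_v\Gamma_a^{[s]}\Delta_a^{[s]}$. So~\eqref{eq:product} holds for
$v\ge v_0$.

The three-term Pl\"ucker relation gives the Hirota equation
\begin{equation}\label{eq:hirota}
\tau_{a,s}^{[1]}\tau_{a,s}^{[-1]}=\tau_{a,s+1}\tau_{a,s-1}(1+\mathcal Y),\qquad
\mathcal Y=\frac{\tau_{a+1,s}\tau_{a-1,s}}{\tau_{a,s+1}\tau_{a,s-1}}.
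\end{equation}
Let $v>-1$, and suppose that~\eqref{eq:product} holds at $v+1$ and $v+2$ for all $a$ and $s$.
Then $\mathcal Y\sim_{v+1}Y_{a,s}$, so $1+\mathcal Y\sim_{v+1}1$. The right-hand sides
of~\eqref{eq:product} satisfy~\eqref{eq:hirota} with $1+\mathcal Y$ replaced by $1$. Solving
for $\tau_{a,s}^{[-1]}$ proves~\eqref{eq:product} at $v$. By descending induction it holds for
all $v>-1$.

The same applies to the space spanned by $1,u,\dots,u^{n-1}$, which has $G_a=\sigma$ and
$\bar Y_{a,s}=-x^{-2}$. Its $\tau_{a,s}$ is a Vandermonde determinant. Dividing by it gives
Laurent polynomials $T_{a,s}$ with
\[
T_{a,s}\sim_v\mathrm{const}\cdot Q_0^{[s+a]}Q_a^{[-s]}/Q_a^{[s]}\qquad(v>-1).
\]
Now $\ord_\xi T_{a,s}\ge0$ is~\eqref{eq:D}. If $\bar Y_{a,s}=-1$ then~\eqref{eq:Q} is
trivial. Otherwise the quotient of the two Hirota equations gives
\[
(1+\bar Y_{a,s})\,\frac{Q_a^{[-s-1]}Q_0^{[s+a-1]}}{Q_a^{[s-1]}}
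\sim_0\mathrm{const}\cdot(1-x^{-2})\,T_{a,s}^{[-1]},
\]
and $\ord_\alpha T_{a,s}^{[-1]}\ge0$ is~\eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
The constant $\eta<1$ is restricted in Steps 4 and 6, in a way that depends only on $n$ and
$L$. Suppose that the claim fails for some $\varepsilon$. In one of the finitely many windows
the counterexamples then form a semialgebraic set on which $t$ is unbounded. By curve
selection~\cite{BCR} there is a counterexample whose coordinates are Puiseux series in
$t^{-1}$. For large $t$ it has $u_L\in I_M$ for one $M$, possibly larger than $M_0$. We use
the data of stage $M$ and put $\zeta=\deg z\in[-\frac12,\frac12]$.

The zeros of $Q_a$ now have the same degrees as the model zeros, and the ratios of matched
leading coefficients are within $\eta$ of $1$. We will show that the two multisets of leading
terms are equal. Then $\dist(V)\to0$, which is a contradiction.

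\smallskip\noindent\textbf{Step 1: the functions $Y_{a,s}$ of the model.}
Let $|v|<\frac12$ and $s\ge1$. Let $k\ge0$ be an integer, $|\deg\beta|\le\frac12$ and
$D=u-u(t^k\beta)$. Then
\begin{equation}\label{eq:factor}
\frac{D^{[-s]}}{D^{[s]}}\sim_v
\begin{cases}x^{-2}&\text{if $s>k$,}\\
(x^{-1}-\beta)/(x-\beta)&\text{if $s=k$,}\\1&\text{if $s<k$.}\end{cases}
\end{equation}
The middle expressions for $\beta$ and $\beta^{-1}$ have product $x^{-2}$. So the polynomial
$F=\prod_j(u-u(yt^j))$ of a string of length $i$, with any centre $y$ of degree at most
$\frac12$ in absolute value, satisfies
\begin{equation}\label{eq:stringfactor}
F^{[-s]}/F^{[s]}\sim_vx^{-2\min(i,s)}\qquad(s\ge0).
\end{equation}
Put $D_a=u-u(wt^{-a})$. These are the detached factors, and $D_0=u-u_L$. Since
$D_a^{[1]}D_a^{[-1]}=D_{a-1}D_{a+1}$, the factors $D_0,\dots,D_{r-1}$ together contribute
$D_{r-1}$ to $G_r$, $1/D_r$ to $G_{r-1}$, and nothing to the other $G_a$. Here
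$wt^{1-r}=t^\ell z$ and $wt^{-r}=t^{\ell-1}z$. Also
$\sigma^{[-s]}/\sigma^{[s]}\sim_v-x^{-2}$ and
$\min(i,s+1)+\min(i,s-1)=2\min(i,s)-\delta_{i,s}$. Collecting factors and
using~\eqref{eq:N}, the model has
\begin{equation}\label{eq:Y}
Y_{a,s}\sim_v-x^{-2N}\frac{1-\theta x}{1-\theta x^{-1}}
=-1+\frac{x^{-N}\sigma\,\Pi^{(a)}_s}{1-\theta x^{-1}}\qquad(|v|<\tfrac12),
\end{equation}
where $N=N^{(a)}_s$. This computation is independent of the positions of the centres.

\smallskip\noindent\textbf{Step 2: Lemma~\ref{lem:product} applies.}
Let $g(v)=\|G_a\|_v$, an even function, and let
$\gamma_s(v)=g(v+s)-g(v-s)=-\|Y_{a,s}\|_v$. By~\eqref{eq:norm} these may be computed from the
model. We have $N\ge1$ at all nodes and $N\ge2$ at active nodes. So~\eqref{eq:Y} gives
$\gamma_s(v)\ge2v$ for $0\le v<\frac12$.

If $\zeta=0$, all degrees are integers and $\gamma_s$ is linear between consecutive integers.
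Hence $g(k+1)-g(k-1)=\gamma_k(1)\ge2$ for $k\ge1$. For an integer $v\ge1$ the number
$\gamma_s(v)=g(v+s)-g(|v-s|)$ is a nonempty sum of such differences. Therefore
$\gamma_s(v)\ge2\min(v,1)$ for all $v\ge0$.

If $\zeta\ne0$, compare with the model at $z=1$. At most one centre has nonzero degree, namely
$\pm\zeta$. By~\eqref{eq:norm} this raises the norm $\|F\|_v$ of its string by
$\sum_j\max(|\zeta|-|v-j|,0)$. That number lies between $0$ and $\frac12-\langle v\rangle$,
where $\langle v\rangle$ is the distance from $v$ to $\Z$. The string occurs at most twice in
$G_a$, so it changes $\gamma_s(v)$ by at most $1-2\langle v\rangle$. The single factor
$D_{r-1}$ or $1/D_r$ changes it by at most $\frac12$. So for $v\ge\frac12$,
\[
\gamma_s(v)\ge2\min(v,1)-1+2\langle v\rangle-\tfrac12\ge\tfrac12.
\]
Thus~\eqref{eq:product}, \eqref{eq:D} and~\eqref{eq:Q} hold for $V$.

\smallskip\noindent\textbf{Step 3: zeros of nonintegral degree.}
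Suppose that colour $a$ has such zeros, and let $\omega$ be the leading term of $wt^{-a}$. In
the model their leading terms are $(\omega t^{-2i})^{\pm1}$ for $0\le i<e$, with some $e\ge1$.
The number $v_1=\deg\omega-e+1$ is positive, and $v_1<1$ if $e>1$. Indeed there are three
possibilities.
\begin{itemize}
\item Only the detached zeros occur, and $e=1$.
\item We have $\zeta>0$ and a string sits at the largest zero of $\Pi^{(r)}_\ell$. Then $a=r$,
$e=\ell$ and $v_1=\zeta$.
\item We have $\zeta<0$ and a string sits at the largest zero of $\Pi^{(r-1)}_{\ell-1}$. With
the detached zeros this gives $a=r-1$, $e=\ell$ and $v_1=1+\zeta$.
\end{itemize}
As $\deg\omega\notin\Z$, the classes $\pm\deg\omega+2\Z$ are disjoint. Let $\xi_i$ be the
leading term of the unique zero of $Q_a$ of degree $\deg\omega-2i$.

Apply~\eqref{eq:D} with $s=e$ and $t^s\xi=\xi_0$, so that $\deg\xi=v_1-1$. There is no zero
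of degree $\deg\omega-2e$. Hence $\rho_0(t^a\xi_0)>0$, that is, $\xi_0=\omega$. Next let
$i<e-1$, and apply~\eqref{eq:D} with $s=e-1-i$ and $t^s\xi=\xi_{e-1}^{-1}$, so that
$\deg\xi\ge-v_1>-1$. The term with $\rho_0$ vanishes, because the degree of its argument is
positive and different from $\deg w$. Hence $\xi_i=t^{2s}\xi_{e-1}$. So
$\xi_i=\omega t^{-2i}$ for all $i$, as in the model.

\smallskip\noindent\textbf{Step 4: zeros of integral degree come in pairs.}
For $j\ge1$ put $\chi_j=\chi(\zeta=0\text{ and }j=M)$. Let $\bar z$ be the leading coefficient
of $z$. Then $\rho_0(\alpha t^j)=\chi_j\delta_{\alpha,\bar z}$. For $1\le a<n$ and $k\ge0$ put
\[
E_{a,k}=\prod_{\alpha\in\C^*}(x-\alpha)^{\rho_a(\alpha t^k)},\qquad
e_{a,k}=\chi_{a+k}\,\chi(a<r).
\]
Counting the model zeros shows that $\deg E_{a,k}\equiv e_{a,k}\pmod2$, and $e_{a,0}=0$. We
claim that, up to a monomial in $x$,
\begin{equation}\label{eq:pairs}
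E_{a,k}=(x-\bar z)^{e_{a,k}}R_{a,k}(u)\qquad\text{for a monic polynomial $R_{a,k}$.}
\end{equation}
For $k=0$ this holds because $Q_a$ is a polynomial in $u$. Let $k\ge1$. The arguments of the
model zeros are bounded away from $\pi$, so $E_{a,k}(-1)\ne0$ if $\eta$ is small.
By~\eqref{eq:D},
\[
\rho_a(\alpha t^k)\le\rho_a(\alpha^{-1}t^k)+\chi_{a+k}\delta_{\alpha,\bar z}.
\]
If $\chi_{a+k}=0$ or $\bar z=1$, the zeros of $E_{a,k}$ are thus invariant under inversion.
The multiplicity of the zero $1$ then has the parity of $e_{a,k}$, and~\eqref{eq:pairs}
follows.

Let $\chi_{a+k}=1$ and $\bar z\ne1$. The zeros are invariant after at most one copy of
$\bar z$ is removed. So it suffices to show that $\rho_a(t^k)$ is even. At any node $(b,s)$,
inequality~\eqref{eq:D} gives $\rho_b(t^{s+1})\le\rho_b(t^{s-1})$, and then~\eqref{eq:Q}
gives $\bar Y_{b,s}(1)=-1$. Since $Y_{b,s}(x)=-G_b^{[s]}(x^{-1})/G_b^{[s]}(x)$, this means
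that
\[
\ord_1G_b^{[s]}=\rho_{b-1}(t^s)+\rho_{b+1}(t^s)-\rho_b(t^{s+1})-\rho_b(t^{s-1})
\]
is even. Here $\rho_0(t^s)=\rho_n(t^s)=0$. By descending induction on $s$ all $\rho_b(t^s)$
are even, and~\eqref{eq:pairs} is proved.

\smallskip\noindent\textbf{Step 5: strings and their centres.}
A nonconstant polynomial in $u$ has at least two zeros in $x$, counted with multiplicity.
Hence for $A,B\in\C[u]$ and $\alpha\in\C^*$,
\begin{equation}\label{eq:cancel}
\text{if $A$ divides $(x-\alpha)B$ in $\C[x^{\pm1}]$, then $A$ divides $B$.}
\end{equation}
By~\eqref{eq:D} for the node $(a,1)$, the polynomial $E_{a,s+1}$ divides
$(x-\bar z)^{\chi_{a+s+1}}E_{a,s-1}$. At most one of $\chi_{a+s+1}$ and $\chi_{a+s-1}$ is
nonzero. So by~\eqref{eq:pairs} and~\eqref{eq:cancel},
\[
S_{a,s}=R_{a,s-1}/R_{a,s+1}
\]
is a polynomial in $u$. Together with Step 3, this shows that the leading terms of the zeros
of $Q_a$ consist of strings and detached zeros exactly as in the model. The only possible
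difference is in the centres $y$ of degree $0$. For length $s$ their values $u(y)$ are the
zeros of $S_{a,s}$, and $\deg S_{a,s}$ is the same as in the model.

Therefore~\eqref{eq:Y} holds for $V$ itself. Let $\bar\Pi$ be the monic polynomial whose zeros
are the limits of the bounded zeros of $\Pi^{(a)}_s$. By~\eqref{eq:Y},
$\ord_\alpha(1+\bar Y_{a,s})\le\ord_\alpha(\sigma\bar\Pi)$. Now~\eqref{eq:Q}
and~\eqref{eq:pairs} show that $S_{a,s}$ divides
\[
(x-\bar z)^{\chi_{a+s-1}}(x-\bar z^{-1})^{e_{a,s+1}}\,\bar\Pi.
\]
At most one of the two exponents is nonzero. By~\eqref{eq:cancel}, $S_{a,s}$ divides
$\bar\Pi$.

\smallskip\noindent\textbf{Step 6: the riggings.}
Let $E'_{a,k}$ and $S'_{a,s}$ be the corresponding polynomials of the model. Then $S'_{a,s}$
also divides $\bar\Pi$. We show that $S_{a,s}=S'_{a,s}$ by descending induction on $s$. If
this holds for all larger lengths, then $E_{a,s-1}/S_{a,s}=E'_{a,s-1}/S'_{a,s}$. The zeros of
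$E_{a,s-1}$ and $E'_{a,s-1}$ are matched with ratios within $\eta$ of $1$. Follow this
matching through the zeros of the common factor. This matches the zeros in $x$ of $S_{a,s}$
and $S'_{a,s}$, with ratios that are products of at most $2L$ numbers within $\eta$ of $1$.

The zeros of $\bar\Pi$ are simple, and all but the largest lie in $[-2,2]$. Their mutual
distances have a positive lower bound that depends only on $n$ and $L$. So for small $\eta$
matched zeros give the same zero of $\bar\Pi$, and $S_{a,s}=S'_{a,s}$. Thus all leading terms
agree with those of the model, which is the required contradiction.
\end{proof}

\end{document}
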